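\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,tikz}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\CP{{\mathbb C}{\mathbb P}}
\def\calJ{{\mathcal J}}
\def\eps{\epsilon}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}

\begin{document}

\title{Counting toric actions on $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all the toric actions on the standard symplectic $\R^4$, with no
assumption at infinity. Besides the linear action there is a two parameter
family of exotic ones, and there are no others. In particular, for every
$n\geq2$, tori and finite cyclic groups have symplectic actions on $\R^{2n}$
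that are smoothly but not symplectically linearizable. The exotic actions come
from an explicit isotopy. To show that the list is complete we use holomorphic
discs whose area is too small for bubbling.

\smallskip

Nous d\'eterminons toutes les actions toriques sur $\R^4$ muni de sa forme
symplectique usuelle, sans hypoth\`ese \`a l'infini. Outre l'action lin\'eaire,
il existe une famille \`a deux param\`etres d'actions exotiques, et il n'y en a
pas d'autres. La classification repose sur des disques holomorphes dont l'aire
est trop petite pour qu'ils d\'eg\'en\`erent.
\end{abstract}

\maketitle

\section{Introduction}

Let $T=\R^2/\Z^2$. A \textbf{toric action} on a connected symplectic
four-manifold is an effective Hamiltonian action of $T$. On $(\R^4,\omega_0)$
every effective smooth $T$-action by symplectomorphisms is toric. Two toric
actions are \textbf{equivalent} if a symplectomorphism intertwines them up to
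an automorphism of $T$. A symplectic action of a compact group on
$(\R^{2n},\omega_0)$ is \textbf{linearizable} if a symplectomorphism conjugates
it to a linear action.

For closed four-manifolds the toric actions have been counted. Karshon, Kessler
and Pinsonnault showed that they fall into finitely many equivalence classes
\cite{kkp-finite}, and that none is exotic: each arises from a standard one by
equivariant blowups of prescribed sizes \cite{kkp}. Their key observation is
that an exceptional class of least area cannot split into the classes of
several holomorphic curves. It is therefore represented for \emph{every} tame
almost complex structure.

For $\R^{2n}$, a question that goes back to Eliashberg asks whether symplectic
actions of compact groups are linearizable; see \cite{kz,chen}. The known
positive answers require control at infinity. Karshon and Ziltener \cite{kz}
linearize Hamiltonian actions whose momentum map is proper, and Chen linearizes
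finite group actions on $\R^4$ that are linear and free outside a compact set;
see \cite{chen}. The counterexamples that we know of are cotangent lifts of
nonlinear smooth actions on $\R^n$, such as those of \cite{cf}. They live in
high dimensions and are not even smoothly linearizable. To our knowledge, the
question has remained open in dimension four, and for toric actions. Karshon
and Lerman \cite{kl} classify noncompact toric manifolds up to equivariant
symplectomorphism, but this does not tell which of them are $\R^{2n}$.

In this paper we show that the answer on $\R^4$ is negative, and we list all
the toric actions.

\bigskip

Let $T$ act on $\C^2$ by rotating the coordinates, with momentum map
$(x,y)=(\pi|z|^2,\pi|w|^2)$. For a relatively open subset $\Omega$ of the
quadrant $[0,\infty)^2$, the \textbf{toric domain} $X_\Omega\subset\C^2$ is the
preimage of $\Omega$. For $a,b\in(0,\infty]$, let
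$$ \Omega_{a,b}=(0,\infty)^2\ \cup\ [0,a)\times\{0\}\ \cup\ \{0\}\times[0,b). $$
The corresponding domain is $X_{a,b}=\C^2\smallsetminus(A_1\cup A_2)$, where
$$ A_1=\{(z,0) \mid \pi|z|^2\geq a\}\quad\text{and}\quad
   A_2=\{(0,w) \mid \pi|w|^2\geq b\}. $$

\begin{Theorem}\label{thm:exist}
For all $a,b\in(0,\infty]$, the domain $X_{a,b}$ is symplectomorphic to
$(\R^4,\omega_0)$.
\end{Theorem}

Transporting the action on $X_{a,b}$, we obtain a toric action $\rho_{a,b}$ on
$\R^4$. Its points with nontrivial stabilizer form two symplectic planes, of
areas $a$ and $b$. So the unordered pair $\{a,b\}$ is an invariant of the
equivalence class. Our main result says that there is nothing else.

\begin{Theorem}\label{thm:main}
Every toric action on $(\R^4,\omega_0)$ is equivalent to $\rho_{a,b}$ for a
unique pair $0<a\leq b\leq\infty$.
\end{Theorem}

Theorem~\ref{thm:exist} is in the spirit of the excision theorems of Tang
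\cite{tang}, Stratmann \cite{stratmann}, and Karshon and Tang \cite{kt}, which
remove a set by pushing it to infinity along itself. A Hamiltonian flow cannot
do this to $A_1$, because the boundary circle would sweep out area. We move the
annulus out of its plane instead.

For Theorem~\ref{thm:main} we apply the key observation of \cite{kkp} to discs.
We cut the manifold so that an orbit bounds a holomorphic disc too small to
split. This disc is visible for an almost complex structure adapted to the
action. It must then persist for one adapted to the round spheres of $\R^4$,
and this restricts the momentum map. Discs of least area have been used for
other purposes by Chekanov \cite{chekanov} and by Shelukhin, Tonkonog and
Vianna \cite{stv}. The convexity step is modelled on Hartogs' extension theorem
and on Tietze's criterion for convexity \cite{tietze}.

Here are some consequences.

\begin{enumerate}
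\item
The group $\Symp(\R^4,\omega_0)$ contains continuum many conjugacy classes of
two dimensional tori. Only $\rho_{\infty,\infty}$ is linearizable. Yet every
toric action on $\R^4$ is \emph{smoothly} linearizable: $X_{a,b}$ is an
invariant star-shaped open set, so an invariant radial rescaling maps it
diffeomorphically onto $\C^2$.

\item
Let $G$ be the circle or a nontrivial finite cyclic group. Then $G$ has
continuum many pairwise nonconjugate symplectic actions on $\R^4$ that are
smoothly but not symplectically linearizable. Indeed, let $G$ act on
$X_{a,\infty}$ by rotating $w$. The fixed point set is a plane of area $a$,
whereas a plane fixed by a linear action has infinite area. (For these groups
one could also remove two half-planes from the $z$-axis, which is within reach
of the excision methods above. We have not seen this pointed out.)

\item
The same holds on $\R^{2n}$ for every $n\geq2$, for these groups and for the
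$n$-torus. Take the product with $\C^{n-2}$. By nonsqueezing \cite{gromov}, the
fixed point set of $G$ has Gromov width $a$.

\item
A toric domain $X_\Omega$ is symplectomorphic to $\C^2$ if and only if
$\Omega=\Omega_{a,b}$ for some $a,b$. For example, the domains
$\{|z|^2<1+2|w|^2\}$ and $\C^2\smallsetminus\{|z|=|w|\geq1\}$ are not, although
they are star-shaped and contain arbitrarily large balls.
\end{enumerate}

We do not classify toric actions on $\R^{2n}$ for $n\geq3$. Nor do we know
whether a finite group action on $\R^4$ that is free away from one point must
be linearizable.

\section{Proof of Theorem \ref{thm:exist}}

Let $B_R\subset\C^2$ be the closed ball of radius $R$ about the origin. To move
$A_1$ away without crossing a given compact set, we send a steep step across
the $z$-plane, and we let the hole of the annulus follow the step.

\begin{Lemma}\label{lem:sweep}
Let $a<\infty$, let $K\subset\C^2\smallsetminus A_1$ be compact, and let $R>0$.
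Then there is a compactly supported symplectomorphism $\psi$ of $\C^2$ that is
the identity on $K\cup\{z=0\}$ and satisfies $\psi(A_1)\cap B_R=\emptyset$.
\end{Lemma}

\begin{proof}
Increase $R$ so that $K\subset B_R$. Choose a closed round disc
$D_0\subset\C$, centred at $0$ and of area $<a$, such that
$K\cap\{w=0\}\subset D_0\times\{0\}$.

Let $f\colon\C\to\R$ be smooth, equal to $2R$ for $|z|\leq R$ and to $0$ for
$|z|\geq2R$. Let $\sigma\colon\R\to[0,1]$ be smooth, equal to $0$ on
$(-\infty,0]$ and to $1$ on $[1,\infty)$. For $0<\eta<R/2$, set
$$ \chi_s(z)=f(z)\,\sigma\big((\re z-s)/\eta\big), $$
where $s$ decreases from $2R$ to $-2R$. Then $\chi_{2R}=0$, and the graph
$\{w=\chi_{-2R}(z)\}$ misses $B_R$. For every $s$, the graph of $\chi_s$ meets
$K$ only over the set
$$ E_s=D_0\ \cup\ \{s\leq\re z\leq s+\eta,\ |\im z|\leq R\}. $$

If $\eta$ is small, there is a smooth family of closed discs $H_s\subset\C$ of
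area $a$ whose interiors contain $E_s$. To see this, take a disc
$\{(\im z)^2\leq q(\re z)\}$ of area $<a$ whose interior contains $D_0$ and the
segment $[-3R,3R]$. Add to $q$ the translate by $s$ of a bump function that
exceeds $R^2$ on $[0,\eta]$ and is supported in $[-\eta,2\eta]$. For small
$\eta$ the area remains $<a$. Now stretch vertically until the area is $a$.

Precede this family by one that joins the round disc $\{\pi|z|^2\leq a\}$ to
$H_{2R}$ through discs of area $a$ whose interiors contain $D_0$. During this
first stage put $\chi_s=0$. The area of the discs is constant, so the whole
family is induced by a compactly supported Hamiltonian isotopy $h_s$ of $\C$.

Let $F_s$ be the time one map of the Hamiltonian $\pm\chi_s(z)\im w$, with the
sign for which $F_s(z,0)=(z,\chi_s(z))$. Then
$\varphi_s=F_s\circ(h_s\times\mathrm{id})$ is a Hamiltonian isotopy of $\C^2$,
whose Hamiltonian can be taken to vanish for large $|z|$. The set
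$\varphi_s(A_1)$ is the graph of $\chi_s$ over the complement of the interior
of $H_s$. So it always misses $K\cup\{z=0\}$, and at the end it misses $B_R$.

Only a compact part of $A_1$ meets the support of the Hamiltonian. Multiply the
Hamiltonian by a function that equals $1$ near the track of this part and has
compact support disjoint from $K\cup\{z=0\}$. The new isotopy agrees with
$\varphi_s$ on $A_1$, and its endpoint is the required $\psi$.
\end{proof}

\begin{Corollary}\label{cor:sweep}
For every compact $K\subset X_{a,b}$ and every $R>0$, there is a compactly
supported symplectomorphism $\psi$ of $\C^2$ that is the identity on $K$ and
satisfies $\psi^{-1}(B_R)\subset X_{a,b}$.
\end{Corollary}

\begin{proof}
Lemma~\ref{lem:sweep}, with the coordinates exchanged, gives a map $\psi_2$
that fixes $K$ and moves $A_2$ off $B_R$. Choose $R'\geq R$ such that $B_{R'}$
contains its support. Lemma~\ref{lem:sweep} also gives a map $\psi_1$ that
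fixes $K\cup A_2$ and moves $A_1$ off $B_{R'}$. If an annulus is empty, take
the corresponding map to be the identity. Then $\psi=\psi_2\psi_1$ moves both
annuli off $B_R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Exhaust $X_{a,b}$ by compact sets $K_j$. We construct radii $R_j\to\infty$ and
compactly supported symplectomorphisms $g_j$ of $\C^2$ such that
$$ K_j\subset g_j(B_{R_j})\subset X_{a,b}
   \quad\text{and}\quad g_j=g_{j-1}\ \text{ on } B_{R_{j-1}}. $$
Start with $g_0=\mathrm{id}$ and $R_0=0$. Given $g_{j-1}$, let
$K=K_j\cup g_{j-1}(B_{R_{j-1}})$. Choose $R_j>R_{j-1}+1$ such that $B_{R_j}$
contains $K$ and the support of $g_{j-1}$. Take $\psi$ from
Corollary~\ref{cor:sweep}, and set $g_j=\psi^{-1}g_{j-1}$. Then
$g_j(B_{R_j})=\psi^{-1}(B_{R_j})$, and the required properties hold. The limit
of the $g_j$ is a symplectomorphism from $\C^2$ onto $X_{a,b}$.
\end{proof}

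\section{Proof of Theorem \ref{thm:main}}

Let $(Y,\omega)$ be a symplectic four-manifold, $L\subset Y$ a Lagrangian
torus, and $J$ an almost complex structure tamed by $\omega$. A
\textbf{$J$-disc} is a nonconstant $J$-holomorphic map
$(D^2,\partial D^2)\to(Y,L)$. It is \textbf{simple} if its injective points are
dense. Its Maslov index is even, because $L$ is orientable. Besides Gromov
compactness \cite{frauenfelder}, transversality for simple curves, and
positivity of intersections \cite{ms}, we use two facts.
\begin{itemize}
\item
\emph{Decomposition} \cite{lazzarini}. If a $J$-disc is not simple, then its
class in $H_2(Y,L)$ is a sum of at least two classes of simple $J$-discs,
repetitions being allowed.
\item
\emph{Monotonicity} \cite{sikorav}. Let $N$ be a compact neighbourhood of a
compact set $\Sigma$. A nonconstant connected compact $J$-holomorphic curve
that meets $\Sigma$ and has its boundary outside $N$ has area at least a
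positive constant, which depends only on $\Sigma$ and on $\omega$ and $J$ in
$N$. For the centre of a standard ball of radius $r$, one can take $\pi r^2$.
\end{itemize}

\bigskip

Let $S\subset Y\smallsetminus L$ be a properly embedded surface that is
holomorphic for a tame structure $J_0$. Let $U$ be an open set that contains
$L$ and has compact closure in $Y\smallsetminus S$. Denote by $\calJ$ the set
of tame structures that agree with $J_0$ outside $U$. The following theorem is
our version of the argument in \cite[\S2]{kkp}.

\begin{Theorem}\label{thm:persist}
Suppose that $\eps>0$ has the following properties.
\begin{enumerate}
\item[(i)]
The $J$-discs of area $\leq\eps$, for all $J\in\calJ$, lie in one compact set.
No $J\in\calJ$ has a nonconstant holomorphic sphere of area $\leq\eps$.
\item[(ii)]
No smooth disc in $Y\smallsetminus S$ with boundary on $L$ has both Maslov
index $0$ or $2$ and area in the interval $(0,\eps)$.
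\item[(iii)]
The $J_0$-discs of area $\leq\eps$ that meet $S$ are embedded and regular, and
their boundaries foliate $L$. They lie in one class $\beta$, which has area
$\eps$, Maslov index $2$, and $\beta\cdot S=1$.
\end{enumerate}
Then for every $J\in\calJ$ there is a $J$-disc of area $\leq\eps$ that meets
$S$.
\end{Theorem}

\begin{proof}
By (i) and Gromov compactness, the set of $J$ that have such a disc is closed.
So we may assume that $J$ is generic. Join $J_0$ to $J=J_1$ by a generic path
$J_\tau$ in $\calJ$. Every simple disc has injective points in $U$. Hence the
pairs consisting of $\tau\in(0,1]$ and an unparametrized simple $J_\tau$-disc
of Maslov index $m$ form a manifold of dimension $m$. In particular, $m\geq0$
for all such discs.

We claim that $\beta$ is never a sum $\beta_1+\ldots+\beta_k$ of $k\geq2$
classes of simple $J_\tau$-discs. Suppose that it is. All the summands have
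positive area, so each has area $<\eps$. Their intersection numbers with $S$
are nonnegative and add up to $1$. So one of the discs meets $S$ and another is
disjoint from $S$. If $\tau=0$, the former contradicts (iii). If $\tau>0$, the
Maslov indices are even, nonnegative, and add up to $2$, so the latter
contradicts (ii).

By this claim, decomposition, and (i), every stable $J_\tau$-disc in the class
$\beta$ is a single simple disc. Thus, for a generic point of $L$, the
$J_\tau$-discs in the class $\beta$ whose boundary passes through this point
form a compact one-manifold. By (iii) it has exactly one boundary point over
$\tau=0$. So it has one over $\tau=1$.
\end{proof}

\begin{Corollary}\label{cor:shell}
Under these hypotheses, $U$ contains no symplectically embedded shell
$\{r\leq|\zeta|\leq2r\}\subset(\R^4,\omega_0)$ with $\pi r^2/4>\eps$ that
separates $L$ from $S$.
\end{Corollary}

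\begin{proof}
Choose $J\in\calJ$ that is standard on the shell. A $J$-disc that meets $S$
passes through a point with $|\zeta|=3r/2$. By monotonicity its area is at
least $\pi r^2/4$.
\end{proof}

\bigskip

Now fix a toric action on $X=(\R^4,\omega_0)$, and let $W=X/T$. By \cite{kl},
$W$ is a surface with corners, and the momentum map induces a map
$\mu\colon W\to\R^2$ that is locally an isomorphism onto an open subset of a
unimodular cone. The interior $W^\circ$ is connected and parametrizes the free
orbits. We write $L_q$ for the orbit over $q\in W^\circ$. At this point we do
not know that $\mu$ is injective.

\begin{Lemma}\label{lem:orbits}
After reparametrizing $T$ and adding a constant to $\mu$, the following hold.
\begin{enumerate}
\item[(a)]
$W$ has one vertex, near which $\mu$ identifies $W$ with the corner of
$[0,\infty)^2$. It has two edges, which $\mu$ maps bijectively to
$[0,a)\times\{0\}$ and $\{0\}\times[0,b)$ for some $a,b\in(0,\infty]$.
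\item[(b)]
A disc in $X$ whose boundary lies on $L_q$ and represents
$m\in\Z^2=H_1(L_q)$ has area $\langle m,\mu(q)\rangle$ and Maslov index
$2(m_1+m_2)$.
\item[(c)]
For each $p_0\in\R^2$ there is $\hbar(p_0)>0$ such that, if
$\mu(q)=\lambda p_0$ with $\lambda\geq\frac12$, no such disc has Maslov index
$0$ or $2$ and area in $(0,\hbar(p_0))$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The fixed point set of a torus acting smoothly on a contractible manifold is
nonempty and connected \cite[Chapters III and IV]{bredon}. So $T$ has exactly
one fixed point, and we normalize the action and $\mu$ to be standard near it.
Applying the same fact to circle subgroups shows that every edge ends at the
vertex. This gives (a).

Let $\alpha$ be an invariant primitive of $\omega_0$. Its contractions with the
generating vector fields form a momentum map that vanishes at the fixed point,
so they are the components of $\mu$. This gives the area in (b). The Maslov
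index is locally constant in $q$, and we compute it near the vertex.

If $p_0=(x_0,y_0)$, the numbers $\langle m,p_0\rangle$ with
$m_1+m_2\in\{0,1\}$ form the set $\{0,y_0\}+\Z(x_0-y_0)$. This set has no
accumulation point, which gives (c).
\end{proof}

The next lemma is the main step. A \textbf{section} over a subset of $\R^2$ is
a continuous right inverse of $\mu$ with values in $W^\circ$.

\begin{Lemma}\label{lem:hartogs}
Let $\Pi\subset\R^2\smallsetminus\{0\}$ be a closed parallelogram. Let $s$ be a
section over the complement in $\Pi$ of the interior of one side. Then $s$
extends to a section over $\Pi$.
\end{Lemma}

\begin{proof}
Suppose that it does not.

\smallskip\noindent
\emph{Step 1: a rational supporting line.}
Choose affine coordinates $(\xi,h)$ in which $\Pi=[-1,1]\times[0,1]$ and the
given side is $h=0$. Choose $d\in(0,1)$ so small that $[-1,1]\times[-d,1]$
misses the origin, and that $s$ extends down to $h=-d$ for $\xi$ near $\pm1$.
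Let $g(\xi)\in[-d,0]$ be the infimum of the heights $\geq-d$ down to which $s$
extends along the vertical segment over $\xi$. Because $\mu$ is a local
diffeomorphism on $W^\circ$, the function $g$ is upper semicontinuous, and $s$
extends to a section over $\{h>g(\xi)\}$. Moreover, $g=-d$ near $\pm1$, and
$\max g=0$ by our assumption.

For $|\sigma|<d/4$, let $\Lambda_\sigma$ be the lowest line of slope $\sigma$
that lies weakly above the graph of $g$. It touches the graph, and over
$[-1,1]$ its height lies in $(-d/2,d/2)$. Any two of these lines cross over
$[-1,1]$, so at most one of them contains the origin. We can thus choose
$\Lambda=\Lambda_\sigma$ that misses the origin, has rational direction, and is
not parallel to the $x$-axis or the $y$-axis. Let $p_0$ be a point where
$\Lambda$ touches the graph. The section does not extend over a neighbourhood
of $p_0$.

Take integral affine coordinates $(u,t)$ on $\R^2$ in which
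$t=\langle v,\,\cdot-p_0\rangle$ vanishes on $\Lambda$ and is positive above
it. Here $v\in\Z^2$ is primitive and $\langle v,p_0\rangle\neq0$. There are
$u_-<u(p_0)<u_+$ and $\rho>0$ such that $s$ is defined over
$$ G=\big([u_--4\rho,\,u_++4\rho]\times(0,4\rho]\big)\ \cup\ G_-\cup G_+, $$
where $G_\pm$ is the closed square of side $8\rho$ centred at $(u_\pm,0)$.
Action-angle coordinates identify the part of $X$ over $s(G)$ with $T\times G$.

\smallskip\noindent
\emph{Step 2: as $p\to p_0$ with $t(p)>0$, the orbit $L_{s(p)}$ becomes
disjoint from any given compact subset of $X$.}
Otherwise some sequence $s(p_j)$ converges to a point $q\in W$ over $p_0$. Take
a neighbourhood of $q$ that $\mu$ identifies with the intersection of a small
disc $D$ about $p_0$ and a closed cone. The set of points of $D\cap\{t>0\}$
that $s$ maps into this neighbourhood is nonempty, open and closed. So the cone
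contains the half-disc $D\cap\{t>0\}$. The edges of $W$ are not parallel to
$\Lambda$, so $q\in W^\circ$. Then $s$ extends over $D$, which is a
contradiction.

\smallskip\noindent
\emph{Step 3: a local cut.}
We first describe a model. From $T\times\R^2$ delete the part over the box
$[u_-,u_+]\times[0,\rho]$. Over the open bottom side of the box, put back the
quotient by the circle subgroup with momentum map $t$, as in a symplectic cut
\cite{lerman}. The part of the resulting manifold over
$(u_-,u_+)\times[-\rho,0]$ is a symplectic product $A\times D(\rho)$. Here $A$
is an open annulus, $D(\rho)$ is the closed disc of area $\rho$, and the added
surface is $S=A\times\{0\}$. Fix a tame structure $J_*$ on the model that is a
product on $A\times D(\rho)$.

Let $\Sigma$ be the preimage of the polygonal arc with successive vertices
\begin{gather*}
(u_-+\rho,0),\ (u_-+\rho,-\rho),\ (u_--\rho,-\rho),\ (u_--\rho,2\rho),\\
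(u_++\rho,2\rho),\ (u_++\rho,-\rho),\ (u_+-\rho,-\rho),\ (u_+-\rho,0).
\end{gather*}
It is compact. Let $N$ be the preimage of the closed $\rho/2$-neighbourhood of
this arc, and let $\hbar_*$ be the monotonicity constant of $\Sigma$, $N$ and
$J_*$. Choose
$$ 0<\delta<\min\big\{\rho,\ \hbar_*,\ \hbar(p_0),\
   \tfrac12|\langle v,p_0\rangle|\big\}. $$
Translate the model by $\delta$ in the $t$ direction, and perform the same
deletion and cut on $X$, using the section $s$. Call the result $Y$; see
Figure~\ref{fig:cut}. Then $Y\smallsetminus S$ is an open subset of $X$.

\begin{figure}[ht]
\begin{tikzpicture}[scale=0.65]
\fill[gray!15] (-7,0) rectangle (7,3.2);
\fill[gray!15] (-7,-1.6) rectangle (-3,0);
\fill[gray!15] (3,-1.6) rectangle (7,0);
\draw[dashed] (-3,0)--(3,0);
\fill[white] (-5,0.8) rectangle (5,1.7);
\draw[dotted] (-5,0.8)--(-5,1.7)--(5,1.7)--(5,0.8);
\draw[very thick] (-5,0.8)--(5,0.8);
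\draw (-4,0.8)--(-4,-0.4)--(-6,-0.4)--(-6,2.5)--(6,2.5)--(6,-0.4)--(4,-0.4)--(4,0.8);
\node at (2,1.2) {$S$};
\node at (6.5,1.4) {$\Sigma$};
\fill (0,0.3) circle (2pt) node[right] {$p$};
\draw[fill=white] (0,0) circle (2pt) node[below] {$p_0$};
\end{tikzpicture}
\caption{The region $G$ (shaded), the deleted box, and the barrier $\Sigma$.}
\label{fig:cut}
\end{figure}

Let $K\subset X$ be the compact set over
$s\big((G\cap\{t\geq\delta/2\})\cup G_-\cup G_+\big)$. Its interior contains
the deleted box. The corresponding part $K_Y$ of $Y$ contains $S$ and $N$.
Choose $r$ such that $\pi r^2/4>\delta$ and $K$ lies in the interior of the
round ball $B_r\subset\R^4$.

Because $\langle v,p_0\rangle\neq0$, the line $\R p_0$ crosses $\Lambda$
transversally. By Step~2 we can choose $p=\lambda p_0$, with $\lambda>\frac12$
and $0<t(p)<\delta/2$, so close to $p_0$ that $L=L_{s(p)}$ is disjoint from
$B_{2r}$. Put $\eps=\delta-t(p)$. Then $L=\gamma\times\partial D(\eps)$ for a
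circle $\gamma\subset A$.

Choose a tame $J_0$ on $Y$ that agrees with $J_*$ on $K_Y$ and on
$A\times D(\eps)$, and that is standard outside a large ball $B_{r'}$. We take
$r'>2r$ so large that the interior of this ball contains the closure of
$A\times D(\eps)$. Let $U$ be the interior of $B_{r'}$ with $K$ removed. The
shell between $B_r$ and $B_{2r}$ lies in $U$ and separates $L$ from $S$. To
contradict Corollary~\ref{cor:shell}, it remains to check (i)--(iii).

\smallskip\noindent
\emph{Step 4: the hypotheses.}
Every $J\in\calJ$ agrees with $J_*$ on $N$. As $\eps<\hbar_*$, a $J$-disc of
area $\leq\eps$ cannot meet $\Sigma$. By the maximum principle it cannot leave
$B_{r'}$. The closure of the side of $\Sigma$ that contains $L$, truncated at
$\partial B_{r'}$, is a compact set $Y_c\subset Y$. All these discs lie in
$Y_c$.

Next, let $\alpha$ be the invariant primitive of $\omega_0$ on
$Y\smallsetminus S\subset X$, and let $\alpha'$ be a primitive of $\omega$ on
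$A\times D(\delta/2)$. Their periods along an orbit of the collapsed circle at
height $t$ are $\langle v,p_0\rangle+t$ and $t-\delta$. So the closed form
$\alpha-\alpha'$ has period $\kappa=\langle v,p_0\rangle+\delta$ around $S$. By
Stokes' theorem, the area of any sphere in $Y$ is an integer multiple of
$\kappa$. As $|\kappa|>\delta>\eps$, this proves (i).

Property (ii) follows from Lemma~\ref{lem:orbits}(c), since $\eps<\hbar(p_0)$.

For (iii), let $f$ be a $J_0$-disc of area $\leq\eps$ that meets $S$. Consider
the nonempty open set $f^{-1}(A\times\operatorname{int}D(\eps))$. On it, the
projection of $f$ to $\operatorname{int}D(\eps)$ is holomorphic. This
projection is also proper, because $Y_c$ meets $A\times D(\eps)$ in a compact
set. So it has positive degree on every component, and each component
contributes at least $\eps$ to the area. It follows that there is one
component, that the degree is one, that the projection to $A$ is constant, and
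that $f$ has no area elsewhere. Thus $f$ parametrizes $\{e\}\times D(\eps)$ for
some $e\in\gamma$. These discs have Maslov index $2$ and their boundaries
foliate $L$. They are regular, since the linearized problem splits into the
standard problems of Maslov indices $2$ and $0$.
\end{proof}

\begin{Corollary}\label{cor:convex}
The action on $X$ is equivalent to the action on a toric domain $X_\Omega$,
where
$$ \Omega=\Omega^\circ\ \cup\ [0,a)\times\{0\}\ \cup\ \{0\}\times[0,b) $$
and $\Omega^\circ$ is a convex open subset of $(0,\infty)^2$.
\end{Corollary}

\begin{proof}
Let $Q$ be the component of $W^\circ\cap\mu^{-1}(\{x+y>0\})$ that contains the
interior points near the vertex. Fix $q_*\in Q$. Let $V$ be the set of $q\in Q$
such that the segment from $\mu(q_*)$ to $\mu(q)$ lifts to a path from $q_*$ to
$q$. It is open. We show that it is closed in $Q$.

Suppose not. Working in a small disc about a boundary point of $V$, we find a
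lifted segment $q_\tau$, $0\leq\tau\leq1$, with $q_\tau\in V$ for $\tau<1$ and
$q_1\notin V$. By uniqueness of lifts, $\mu(q_*)$, $\mu(q_0)$ and $\mu(q_1)$
are not collinear. The lifts of the segments from $\mu(q_*)$ to $\mu(q_\tau)$
give a section over the triangle with these vertices, minus the side from
$\mu(q_*)$ to $\mu(q_1)$. This section extends near both ends of that side.
Apply Lemma~\ref{lem:hartogs} to a thin parallelogram in the triangle, resting
on almost all of that side. We get $q_1\in V$, a contradiction.

So $V=Q$ for every $q_*$. Hence $\mu$ maps $Q$ diffeomorphically onto a convex
open set $\Omega^\circ$. If $\Omega^\circ$ contained a point with $y<0$, we
could join it to a point of $\Omega^\circ$ just above the horizontal edge, near
the vertex. The lift of this segment would run into the edge, which is not in
$Q$. The same applies to $x<0$, so $\Omega^\circ\subset(0,\infty)^2$.

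A boundary point of $Q$ in $W^\circ$ must lie over $\{x+y=0\}$, hence over the
origin. But then $\Omega^\circ$ would contain a half-disc about the origin.
So there is no such point, and $Q=W^\circ$.

By Lemma~\ref{lem:orbits}(a), $\mu$ therefore identifies $W$ with the
relatively open subset $\Omega$ of the quadrant. A toric manifold is determined
by the map $\mu\colon W\to\R^2$ whenever $H^2(W;\Z^2\times\R)=0$
\cite[Theorem~1.3]{kl}. This holds here, as $\Omega$ is contractible.
\end{proof}

Theorem~\ref{thm:main} is now reduced to the following statement; uniqueness of
the pair $(a,b)$ was noted in the introduction.

\begin{Lemma}
In Corollary~\ref{cor:convex}, $\Omega^\circ=(0,\infty)^2$.
\end{Lemma}

\begin{proof}
Suppose not. Then the closed convex set $\overline\Omega$ does not contain both
half-axes. By symmetry we may assume that it meets the $x$-axis in $[0,c_*]$,
with $0<c_*<\infty$. For integers $n\geq0$ put
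$$ c_n=\sup_{\overline\Omega}\,(x-ny)\ \in\ [c_*,\infty]. $$
Separating $(c_*+1,0)$ from $\overline\Omega$ by a line shows that, for large
$n$, the supremum is finite and attained.

We will choose $n\geq1$ with $c_n<\infty$, and a point
$p=(x,y)\in\Omega^\circ$, such that the number $\eps=c_n-(x-ny)$ lies in
$(0,c_n)$ and has the following property:
\begin{equation}\label{eq:gap}
\langle m,p\rangle\notin(0,\eps)\quad
\text{for all } m\in\Z^2 \text{ with } m_1+m_2\in\{0,1\}.
\end{equation}

Suppose first that $c_n>c_*$ for all $n$. For large $n$ the supremum is then
attained at a point $p_0\in(0,\infty)^2$. Take $p=\lambda p_0$ with $\lambda<1$
close to $1$. Then $p\in\Omega^\circ$ and $\eps=(1-\lambda)c_n<\hbar(p_0)$. So
\eqref{eq:gap} holds by the proof of Lemma~\ref{lem:orbits}(c).

Otherwise, let $n$ be the least integer with $c_n=c_*$. If $n=0$, then $\R^4$
embeds in the cylinder $\{\pi|z|^2\leq c_*\}$, contrary to nonsqueezing
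\cite{gromov}. So $n\geq1$, and there is a point $p_1=(x_1,y_1)\in\Omega^\circ$
with $x_1-(n-1)y_1>c_*$. For a large integer $k$, put
$$ \eps=c_*/k\quad\text{and}\quad p=\big(c_*+(n-1)\eps,\ \eps\big). $$
On the line $y=\eps$, the point $p$ lies between the two segments that join
$p_1$ to $(0,0)$ and to $(c_*,0)$. So $p\in\Omega^\circ$. Both of its
coordinates are multiples of $\eps$, which gives \eqref{eq:gap}.

In either case, let $Y$ be the toric manifold with momentum image
$$ \{x\geq0,\ y\geq0,\ x-ny\leq c_n\}, $$
and let $J_0$ be its standard complex structure. It is the total space of the
line bundle of degree $-n$ over $\CP^1$. The zero section has area $c_n$, and
the surface $S$ over the slanted edge is a fibre. The complement
$Y\smallsetminus S$ is the toric domain $\{x-ny<c_n\}$ in $\C^2$, which
contains $X=X_\Omega$. Let $L$ be the orbit over $p$.

Using $X\cong\R^4$, choose $r$ with $\pi r^2/4>\eps$ such that $L$ lies in the
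interior of $B_r$. Let $U\subset X$ be the interior of $B_{3r}$. The shell
between $B_r$ and $B_{2r}$ separates $L$ from $S$. We check (i)--(iii).

The squared norm on the negative line bundle is a proper
$J_0$-plurisubharmonic function, so the maximum principle confines all
$J$-discs to one compact set. The area of any sphere is a multiple of
$c_n>\eps$. This gives (i). Property (ii) is \eqref{eq:gap}, by the formulas
for area and Maslov index in $\C^2$.

For (iii) we use the classification of holomorphic discs with boundary on a
free orbit, due to Cho and Oh \cite{co}. It applies because $(Y,J_0)$ is an
invariant open subset of a Hirzebruch surface. It says that the class of a
$J_0$-disc is $\sum k_i\beta_i$, where $k_i\geq0$ is its intersection number
with the $i$th toric divisor and $\beta_i$ is the basic class of Maslov index
$2$ dual to this divisor. It also says that the discs in a basic class are
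embedded and regular and form one $T$-orbit, so that their boundaries foliate
$L$. Here the three basic classes have areas $x$, $y$ and $\eps$, the last one
belonging to $S$. Hence a $J_0$-disc of area $\leq\eps$ that meets $S$ lies in
this last class. This gives (iii).

We have contradicted Corollary~\ref{cor:shell}.
\end{proof}

\end{document}
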